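\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ovl}{\overline}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\val}{val}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\newtheorem{const}[thm]{Construction}
\newtheorem{assume}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Integral points on cubic threefolds\\ and sums of four cubes}
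\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Assuming Schinzel's hypothesis, we show that every integer is a sum of four integer cubes. This is a special case of a strong approximation theorem, proved under the same hypothesis, for smooth affine cubic hypersurfaces in four or more variables with a suitable rational line at infinity. The proof is a fibration method for affine conics whose classes as torsors may have any order.
\end{abstract}

\tableofcontents

\section{Introduction}\label{s:intro}

This paper develops a fibration method for integral points on varieties fibered into affine conics, in the situation where the fibers are torsors of uncontrolled order and $2$-descent does not apply. We will use it on threefolds of the form
\begin{equation}\label{e:main}
su^2+2cuv+tv^2+2A(s,t)u+2B(s,t)v+C(s,t)=0,
\end{equation}
where $c\in\QQ$ and $A,B,C\in\QQ[s,t]$. Our main results are \textbf{conditional}: they assume Schinzel's hypothesis (H) in its classical form over $\ZZ$ (see \S\ref{ss:schinzel}), and no other conjecture. For the best known threefold of this kind the result reads as follows.

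\begin{thm}\label{t:cubes}
Assume \textup{(H)}. Then for every integer $n$ the equation
\begin{equation}\label{e:cubes}
x_1^3+x_2^3+x_3^3+x_4^3=n
\end{equation}
has a solution in integers. If $n\neq0$, the integer solutions are dense in the product, over all primes $\ell$, of the sets of solutions in $\ZZ_\ell$.
\end{thm}

\begin{rem}
The solubility of \eqref{e:cubes} for all $n$ is the classical four cubes problem, see~\cite{Mor36}. Dem'yanenko~\cite{Dem66} solved it for $n\not\equiv\pm4 \pmod 9$ by means of polynomial identities, and by Davenport's theorem~\cite{Dav39} the exceptions have density zero. The classes $\pm4$ modulo $9$ remain open, and they are not reached by identities of small degree (see~\cite{Sch68},~\cite{Mor70}). We know of no earlier deduction of the full statement from a standard conjecture.
\end{rem}

To state the general result, let $F$ be a nonsingular cubic form over $\QQ$ which vanishes on a projective line $\lambda$ defined over $\QQ$. The partial derivatives of $F$ restrict to binary quadratic forms on $\lambda$. We will say that $\lambda$ is \textbf{split} if the $\QQ$-span of these forms contains the square of a non-zero linear form. A variety $U$ over $\QQ$ satisfies \textbf{strong approximation} (off the real place) if $U(\QQ)$ is dense in $U(\A_f)$, where $\A_f$ is the ring of finite ad\`eles.

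\begin{thm}\label{t:cubic}
Assume \textup{(H)}. Let $N\geq4$ and let $\varphi\in\ZZ[x_1,\dots,x_N]$ be a cubic polynomial defining a smooth hypersurface $U\subseteq\A^N_\QQ$. Suppose that the cubic part of $\varphi$ is nonsingular and vanishes on a split line. Then $U$ satisfies strong approximation. In particular, if $\varphi$ has a zero in $\ZZ_\ell^N$ for every prime $\ell$, then it has a Zariski dense set of zeros in $\ZZ^N$.
\end{thm}

\begin{rem}
The span in the definition above has dimension $2$ or $3$, and in the second case $\lambda$ is automatically split. In the first case it becomes split over an extension of degree at most $2$. Since every smooth cubic hypersurface of dimension at least $2$ contains a line over $\ovl{\QQ}$, the existence of a split line is only a rationality condition, and puts no restriction on the geometry of $U$. For example, the theorem applies to $f(x_1,x_2)+g(x_3,x_4)=n$ whenever $n\neq0$ and $f,g$ are separable binary cubic forms, each with a rational linear factor.
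\end{rem}

\begin{rem}
Hypothesis (H) is used once, in Proposition~\ref{p:admissible}, for two linear polynomials and one polynomial of degree at most $10$ (degree $6$ in the case of four cubes). This instance of (H) is open, and we do not know how to avoid it.
\end{rem}

For general cubic polynomials with nonsingular cubic part, the circle method requires about ten variables, see~\cite{BHB09}. In low dimension one turns to fibrations. Colliot-Th\'el\`ene and Xu~\cite{CTX13} treated families of affine quadrics of dimension at least $2$, and Colliot-Th\'el\`ene and Harari~\cite{CTH16} treated families of homogeneous spaces of semisimple groups. These results rest on strong approximation for simply connected groups. An affine conic, on the other hand, is a torsor under a torus, and its integral points are governed by the class group of a quadratic order. For equations $x^2-ay^2=P(t)$, where this order is the same for all fibers, results conditional on (H) were obtained in special cases by Gundlach~\cite{Gun13} and Mitankin~\cite{Mit20}.

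The closest earlier work, and our starting point, is that of Harpaz~\cite{Har19}, in which the order varies. Harpaz adapts the descent-fibration method of Swinnerton-Dyer to prove, unconditionally, the existence of $S$-integral points on certain log K3 surfaces. His fibers have the form $ax^2+by^2=1$. Their classes are killed by $2$, so it is enough to find a fiber with a small $2$-Selmer group. In \eqref{e:cubes}, the substitution $s=x_1+x_2$, $u=x_1-x_2$, $t=x_3+x_4$, $v=x_3-x_4$ leads instead to the conics
\begin{equation}\label{e:cubes-2}
su^2+tv^2=\tfrac13(4n-s^3-t^3).
\end{equation}
Their classes involve an ideal whose norm is the right hand side, and there is no reason for such a class to have order a power of $2$. One therefore has to control the entire class group.

We do this by keeping the quadratic \textbf{field} fixed and letting only the \textbf{conductor} of the order vary. If the field is real and the conductor is a large split prime $p$ with $(p-1)/2$ prime, then a single unit accounts for all but a factor $2$ of the growth of the class group. What remains is a group of bounded order. We overcome it by forcing the fiber to degenerate at finitely many auxiliary primes, at each of which it has two kinds of local integral points. The congruence conditions of strong approximation can be built into the same finite group.

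Several ingredients have a history. Primes $p$ for which $p-1$ is a small multiple of a prime were used by Schinzel and Sierpi\'nski~\cite{SS58} to deduce Artin's primitive root conjecture from (H), and units which generate residue groups appear in Weinberger's work on Euclidean rings~\cite{Wei73}. The combination of (H) with the reciprocity law is due to Colliot-Th\'el\`ene and Sansuc~\cite{CTS82}. The use of split prime factors to move within a genus of binary forms goes back at least to Bernays~\cite{Ber12}, and our auxiliary primes play a role similar to the auxiliary places in Harari's fibration method~\cite{Har94}.

In \S\ref{s:norm} we prove an unconditional local-global statement for norm equations with a prime conductor. In \S\ref{s:main} we show that, under (H), the threefolds \eqref{e:main} have enough fibers to which this statement applies.

\section{Norm equations with a prime conductor}\label{s:norm}

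Let $K$ be a real quadratic field, with conjugation $\xi\mapsto\ovl{\xi}$ and norm $\Nm$. Let $\Sigma$ be a finite set of primes which contains $2$ and the primes ramified in $K$. In this section we solve equations $\Nm(\xi)=a$ subject to integrality conditions, to congruence conditions at $\Sigma$, and to one further congruence condition at a large prime $p$. The main result is Proposition~\ref{p:final-step}. Throughout, ``unramified outside $\Sigma$'' refers to finite primes only.

\subsection{Preliminaries}

For a prime $\ell$ write $K_\ell=K\otimes\QQ_\ell$ and $\OO_\ell=\OO_K\otimes\ZZ_\ell$. Let $T$ be the torus of elements of norm $1$ in $K$, and put $T(\ZZ_\ell)=T(\QQ_\ell)\cap\OO_\ell^*$.

\begin{define}
A \textbf{level} is a product $\Lambda=\prod_\ell\Lambda_\ell$ of compact open subgroups $\Lambda_\ell\subseteq T(\QQ_\ell)$ such that $\Lambda_\ell=T(\ZZ_\ell)$ for all $\ell\notin\Sigma$. Its \textbf{class group} is
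$$ \Cl=T(\A_f)/T(\QQ)\Lambda. $$
\end{define}

We fix a level for the rest of this section. If $\ell\notin\Sigma$ splits in $K$ and $\fl$ is a prime above it, we identify $K_\ell$ with $\QQ_\ell\times\QQ_\ell$ so that the first factor is the completion at $\fl$. We then set
$$ \varpi_\fl=(\ell,\ell^{-1})\in T(\QQ_\ell)\subseteq T(\A_f) $$
and write $[\fl]$ for the class of $\varpi_\fl$ in $\Cl$.

\begin{lem}\label{l:class-field}
The group $\Cl$ is finite. There is a totally real Galois extension $E/\QQ$, containing $K$ and unramified outside $\Sigma$, and an isomorphism $\Gal(E/K)\cong\Cl$ which takes the Frobenius of each $\fl$ as above to $[\fl]$. The non-trivial element of $\Gal(K/\QQ)$ acts on $\Gal(E/K)$ by inversion.
\end{lem}
\begin{proof}
Send an id\`ele $\beta$ of $K$ to the finite part of $\beta/\ovl{\beta}$. This is a continuous homomorphism to $T(\A_f)$. It is surjective by Hilbert's Theorem 90, applied to $K_\ell^*$ and, for $\ell\notin\Sigma$, to $\OO_\ell^*$. The induced map onto $\Cl$ has an open kernel, which contains $K^*$, the archimedean components, and $\OO_\ell^*$ for all $\ell\notin\Sigma$. Replacing $\beta$ by $\ovl{\beta}$ inverts the image, so this kernel is stable under conjugation. All the claims now follow from class field theory.
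\end{proof}

\subsection{Switching primes}

We will need split primes in prescribed classes which also divide a value of a given polynomial. The next proposition provides them.

\begin{prop}\label{p:chebotarev}
Let $L$ be a number field such that
\begin{enumerate}[(1)]
\item $K$ is not contained in the Galois closure of $L$ over $\QQ$;
\item $L$ has no quadratic subfield which is unramified outside $\Sigma$.
\end{enumerate}
Then for every $g\in\Cl$ there are infinitely many primes $\mathfrak{L}$ of $KL$, of degree $1$ over $\QQ$, such that the rational prime $\ell$ below $\mathfrak{L}$ is congruent to $3$ modulo $4$ and the prime $\fl$ of $K$ below $\mathfrak{L}$ satisfies $[\fl]=g$.
\end{prop}
\begin{proof}
Let $E'=E(\sqrt{-1})$. Since $E$ is totally real we have $\Gal(E'/K)=\Cl\times\{\pm1\}$, and $\Gal(K/\QQ)$ acts on this group by inversion. Moreover $E'/\QQ$ is unramified outside $\Sigma$.

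We claim that $E'\cap KL=K$. By (1), every field between $K$ and $KL$ has the form $KL_1$ with $L_1\subseteq L$, and $KL_1/K$ is abelian only if $L_1/\QQ$ is. Write $E'\cap KL=KL_1$. Then $KL_1$ is abelian over $\QQ$, so $\Gal(K/\QQ)$ acts trivially on $\Gal(KL_1/K)$. It also acts by inversion. Hence $\Gal(KL_1/K)\cong\Gal(L_1/\QQ)$ is killed by $2$, and $L_1$ is a compositum of quadratic fields. These lie in $E'$ and so are unramified outside $\Sigma$. By (2) we get $L_1=\QQ$, proving the claim.

It follows that $\Gal(E'L/KL)=\Cl\times\{\pm1\}$. By Chebotarev's theorem, infinitely many degree $1$ primes of $KL$ have Frobenius $(g,-1)$.
\end{proof}

\begin{define}
A \textbf{switching set} is a collection of distinct primes $\ell_g$, for $g\in\Cl$, and one more prime $\ell_*$, all outside $\Sigma$ and split in $K$, together with primes $\fl_g,\fl_*$ of $K$ above them such that $[\fl_g]=g$ and $[\fl_*]=1$. We refer to the $\ell_g$ and $\ell_*$ as \textbf{switching primes}.
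\end{define}

\begin{const}\label{c:b}
Suppose given a switching set. Since $[\fl_*]=1$, we may choose $\gamma\in T(\QQ)\cap\varpi_{\fl_*}\Lambda$. Write $\gamma=\beta/\ovl{\beta}$ with $\beta\in K^*$, and put
$$ b=\Nm(\beta)\in\QQ^*. $$
The valuations of $\beta$ at the two primes above $\ell_*$ differ by $1$, while its valuations at the two primes above any other split $\ell\notin\Sigma$ agree. Hence $\val_{\ell_*}(b)$ is odd, and $\val_\ell(b)$ is even for every other $\ell\notin\Sigma$.
\end{const}

\subsection{Global solutions}

\begin{prop}\label{p:final-step}
Fix a switching set and $b$ as in Construction~\ref{c:b}. The following holds for every sufficiently large prime $p$ such that $p$ splits in $K$, $(p-1)/2$ is prime and $\left(\frac{b}{p}\right)=-1$.

Let $a\in\QQ^*$ have valuation $1$ at every switching prime. Suppose given, for every prime $\ell$, an element $\xi_\ell\in K_\ell$ of norm $a$, with $\xi_\ell\in\OO_\ell$ for $\ell\notin\Sigma\cup\{p\}$. Then there is an element $\xi\in K$ of norm $a$ such that
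\begin{enumerate}[(1)]
\item $\xi\in\Lambda_\ell\xi_\ell$ for $\ell\in\Sigma$;
\item $\xi\in\OO_\ell$ for $\ell\notin\Sigma\cup\{p\}$;
\item $\xi/\xi_p\in1+p\OO_p$.
\end{enumerate}
\end{prop}
\begin{proof}
Since $K$ is real, a suitable power $\varepsilon$ of its fundamental unit is an element of infinite order in $T(\QQ)\cap\Lambda$. We take $p$ so large that it is neither in $\Sigma$ nor a switching prime, and that $\beta$ and $\varepsilon^2-1$ lie in $\OO_p^*$. Let $\fp$ be a prime above $p$. Reduction modulo $\fp$ gives a homomorphism
$$ r\colon T(\ZZ_p)\longrightarrow\FF_p^* $$
with kernel $T(\ZZ_p)\cap(1+p\OO_p)$. The squares in $\FF_p^*$ form a group of prime order and $r(\varepsilon^2)\neq1$, so $r(\varepsilon^2)$ generates this group. On the other hand $\gamma=b/\ovl{\beta}^2$, so $r(\gamma)$ is not a square.

The equation $\Nm(\xi)=a$ is soluble in every $\QQ_\ell$ by assumption, and in $\mathbb{R}$ because $K$ is real. By the Hasse norm theorem it has a solution $\xi_0\in K$. At each switching prime we replace $\xi_\ell$ by $(1,a)$, which does not affect the statement. Then both $\xi_\ell$ and $\varpi_\fl\xi_\ell=(\ell,a/\ell)$ lie in $\OO_\ell$.

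The family $(\xi_\ell/\xi_0)_\ell$ is an element of $T(\A_f)$. Let $g^{-1}$ be its class in $\Cl$. Multiplying $\xi_{\ell_g}$ by $\varpi_{\fl_g}$, we make this class trivial. Hence there is an element $\xi\in T(\QQ)\xi_0$ with $\xi\in\Lambda_\ell\xi_\ell$ for every $\ell$. It satisfies (1) and (2), and $\xi/\xi_p\in T(\ZZ_p)$.

The element $\gamma\xi$ also satisfies (1) and (2), because $\varpi_{\fl_*}\xi_{\ell_*}$ is integral. Replacing $\xi$ by $\gamma\xi$ if necessary, we may therefore assume that $r(\xi/\xi_p)$ is a square. Multiplication by a power of $\varepsilon^2$ preserves (1) and (2), and for a suitable power it gives $r(\xi/\xi_p)=1$. This is (3).
\end{proof}

\section{Integral points on families of affine conics}\label{s:main}

Let $\varphi(s,t,u,v)$ be the left hand side of \eqref{e:main}, and let $U\subseteq\A^4_\QQ$ be the threefold $\varphi=0$. We regard $U$ as a family of affine conics over the $(s,t)$-plane. Put
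$$ \Delta=c^2-st,\qquad J=cA-sB,\qquad M=A^2-sC,\qquad
R=\det\begin{pmatrix}s&c&A\\ c&t&B\\ A&B&C\end{pmatrix}. $$
Expanding the determinant gives
\begin{equation}\label{e:det}
sR=\Delta M-J^2.
\end{equation}
Where $s\neq0$, the substitution $w=su+cv+A$ transforms \eqref{e:main} into
\begin{equation}\label{e:w}
w^2=\Delta v^2+2Jv+M.
\end{equation}
Where $s\Delta\neq0$, the further substitution $z=\Delta v+J$ transforms it into
\begin{equation}\label{e:z}
z^2-\Delta w^2=-sR.
\end{equation}
Finally, let
$$ j(s)=J(s,c^2/s),\qquad m(s)=M(s,c^2/s) $$
be the restrictions of $J$ and $M$ to the curve $t=c^2/s$, along which $\Delta$ vanishes.

\subsection{Main results}

We first state a theorem in which $A,B,C$ may have any degree, and then check its hypotheses for cubics.

\begin{assume}[Condition (G)]\
\begin{enumerate}[(1)]
\item The threefold $U$ is smooth and $\varphi(0,t,u,v)$ is absolutely irreducible.
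\item We have $R=R_0P$ in $\QQ[s,t]$, where $R_0$ divides $\Delta$ and $P$ is absolutely irreducible. We write $\Gamma$ for the curve $P=0$.
\item The functions $s$, $\Delta$ and $s\Delta$ are non-zero on $\Gamma$, and none of them is a square in $\ovl{\QQ}(\Gamma)$.
\item Either $j\neq0$, or $j=0$ and $m$ has a zero of odd order at some point of $\ovl{\QQ}^*$. We say that $U$ is of \textbf{type I} in the first case and of \textbf{type II} in the second.
\end{enumerate}
\end{assume}

\begin{thm}\label{t:main}
Assume \textup{(H)}. If Condition \textup{(G)} holds then $U$ satisfies strong approximation.
\end{thm}

Strong approximation depends only on the $\QQ$-variety $U$. In the deductions below we may therefore make affine changes of coordinates over $\QQ$.

\begin{proof}[Proof of Theorem~\ref{t:cubes} assuming Theorem~\ref{t:main}]
We may assume $n\neq0$. By \eqref{e:cubes-2}, our smooth threefold has the form \eqref{e:main} with $c=A=B=0$ and $C=(s^3+t^3-4n)/3$. The polynomial $tv^2+(t^3-4n)/3$ is absolutely irreducible. We have $\Delta=-st$ and $R=stC$, and the curve $C=0$ is a smooth plane cubic. On it each of $s,t$ has a simple zero at which the other does not vanish, so $s$, $t$ and $st$ are non-squares. Finally $j=0$ and $m=-s(s^3-4n)/3$. Thus Condition (G) holds, and \eqref{e:cubes} satisfies strong approximation.

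It remains to solve \eqref{e:cubes} in each $\ZZ_\ell$. For $\ell\geq5$ use the identity $6k=(k+1)^3+(k-1)^3+(-k)^3+(-k)^3$. In $\ZZ_2$ every unit is a cube, and one of $n,n-1$ is a unit. In $\ZZ_3$ every element congruent to $\pm1$ modulo $9$ is a cube, and $n$ differs from such an element by a sum of three terms from $\{0,\pm1\}$.
\end{proof}

\begin{prop}\label{p:geometry}
Suppose that $\varphi$ has degree $3$, that its cubic part is nonsingular and that $U$ is smooth. Then Condition \textup{(G)} holds.
\end{prop}
\begin{proof}
We work over $\ovl{\QQ}$. The closure $X\subseteq\PP^4$ of $U$ is a smooth cubic threefold, and its hyperplane section at infinity is a smooth cubic surface containing the line $\lambda\colon s=t=0$. By the Lefschetz theorem the Picard group of $X$ is generated by the hyperplane class. Hence $X$ contains no plane and all its hyperplane sections are integral. This gives (1).

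Let $\widetilde{X}$ be the blow-up of $X$ along $\lambda$. Projection from $\lambda$ makes $\widetilde{X}$ a conic bundle over $\PP^2$, whose discriminant is a quintic curve with affine equation $R=0$. We use two standard facts. First, as $\widetilde{X}$ is smooth, the quintic has at worst ordinary double points, and the conic over a double point has rank $1$ (see~\cite[Proposition 1.2]{Bea77}). In particular the double points lie on the conic $\Theta\subseteq\PP^2$ with affine equation $\Delta=0$. Second, the quintic meets the line at infinity in five distinct points, because a line on a smooth cubic surface lies in exactly five tritangent planes. So the quintic is smooth at these points and transversal to the line at infinity.

Consider a component of the quintic, of degree $e$, which is not contained in $\Theta$. It meets the union of the other components in $e(5-e)$ distinct points, all on $\Theta$. B\'ezout's theorem gives $e(5-e)\leq2e$, that is, $e\geq3$. The components contained in $\Theta$ have total degree at most $2$. Hence there is exactly one component $\Gamma$ not contained in $\Theta$, and by uniqueness it is defined over $\QQ$. This gives (2).

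The curve $\Gamma$ has at least three points at infinity, so at one of them both $s$ and $t$ have simple poles. There $s$ and $s\Delta$ have odd order, so they are not squares. Suppose that $\Delta$ were a square on $\Gamma$. The two lines in the fiber over the generic point of $\Gamma$ meet $\lambda$ in the two zeros of $su^2+2cuv+tv^2$, so each would be defined over $\ovl{\QQ}(\Gamma)$. They would sweep out two distinct divisors $Y_1,Y_2\subseteq\widetilde{X}$. The Picard group of $\widetilde{X}$ has rank $2$ and $Y_1$ has degree $0$ on the general fiber, so a multiple of $Y_1$ is linearly equivalent to a pullback from $\PP^2$. But $Y_1$ has positive intersection with a general line of the ruling of $Y_2$, which lies in a fiber. This contradiction proves (3).

Finally, suppose $j=0$. On the open set $s\neq0$ put $\delta=t-c^2/s$. Then $\Delta=-s\delta$ and $\delta$ divides $J$. By \eqref{e:det}, $\delta$ divides $R$ and $R/\delta\equiv-M\pmod\delta$. The closure of the curve $\delta=0$ is thus a component of the quintic. It meets $\Gamma$ in at least three ordinary double points, none at infinity, and at most one of them has $s=0$. At any other, the restriction of $R/\delta$ to $\delta=0$ has a simple zero. This gives (4).
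\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:cubic} assuming Theorem~\ref{t:main}]
Choose coordinates $(u,v,y)$, with $y\in V=\QQ^{N-2}$, such that the split line $\lambda$ is $y=0$. The cubic part of $\varphi$ is
$$ F=q_y(u,v)+(\text{terms of degree at most $1$ in $u,v$}), $$
where $y\mapsto q_y$ is a linear map $q$ from $V$ to the space of binary quadratic forms. As $F$ is nonsingular along $\lambda$, the forms in $q(V)$ have no common zero.

Suppose first that $N=4$. Then $q(V)$ is a pencil without base points, so over $\ovl{\QQ}$ it contains exactly two squares up to scalars. One of them is rational by assumption, hence so is the other. In suitable coordinates we therefore have $q_{(s,t)}=su^2+tv^2$. After translating $s$ and $t$, the polynomial $\varphi$ has the form \eqref{e:main}. Proposition~\ref{p:geometry} and Theorem~\ref{t:main} now apply.

Let $N>4$. For a general $2$-dimensional subspace $V_1\subseteq V$, the cubic surface given by $F=0$ and $y\in V_1$ is smooth. Indeed, it is smooth away from $\lambda$ by Bertini's theorem, and along $\lambda$ because $q(V_1)$ has no base points. Moreover, the rational $V_1$ such that $q(V_1)$ contains the square of a non-zero rational linear form are Zariski dense in the Grassmannian. This is clear if $\dim q(V)=2$. If $\dim q(V)=3$, the pairs $(y,y')$ with $q_y=(\alpha_1 u+\alpha_2 v)^2$ are parameterized by an affine space, and their spans dominate the Grassmannian because every pencil contains a square over $\ovl{\QQ}$.

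Choose $V_1$ with both properties, and let $\pi\colon U\to V/V_1\cong\A^{N-4}$ be the projection. All fibers of $\pi$ have the same nonsingular cubic part, which vanishes on a split line. Let $S$ be a non-empty finite set of primes, and let $W_\ell\subseteq U(\QQ_\ell)$ be non-empty open sets for $\ell\in S$. We may assume that $S$ is large. By the Lang--Weil estimate and Hensel's lemma, the fiber over any $S$-integral point then has a $\ZZ_\ell$-point for every $\ell\notin S$. By generic smoothness and strong approximation for $\A^{N-4}$, there is an $S$-integral point whose fiber is smooth and meets every $W_\ell$. We conclude by applying the case $N=4$ to this fiber.
\end{proof}

It remains to prove Theorem~\ref{t:main}.

\subsection{An outline of the proof}

\begin{enumerate}[(1)]
\item In \S\ref{ss:slice} we fix the coordinate $s=s_0$. The singular fibers of the resulting pencil determine a number field $L$, and we arrange that $L$ has no quadratic subfield ramified only at the primes considered so far.
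\item In \S\ref{ss:field} we choose $D>0$ and restrict to the fibers with $\Delta=D\tau^2$. These are all norm equations for the same field $K=\QQ(\sqrt D)$. For $\tau$ close to $-1$ the approximation conditions determine one level $\Lambda$, and hence one finite class group.
\item In \S\ref{ss:admissible} we choose a switching set and apply (H). This produces a prime value $\tau=p$ for which the right hand side of the norm equation is divisible by the switching primes and has just one uncontrolled prime factor.
\item In \S\ref{ss:proof} the reciprocity law gives a local point at this last prime, and Proposition~\ref{p:final-step} gives a global one.
\end{enumerate}

\subsection{Schinzel's hypothesis and Hilbert's theorem}\label{ss:schinzel}

Hypothesis (H) is the following statement of Schinzel and Sierpi\'nski~\cite{SS58}.

\begin{assume}[Hypothesis (H)]
Let $f_1,\dots,f_k\in\ZZ[x]$ be non-constant irreducible polynomials with positive leading coefficients. Suppose that no prime divides $f_1(x)\cdots f_k(x)$ for all $x\in\ZZ$. Then there are infinitely many positive integers $x$ for which $f_1(x),\dots,f_k(x)$ are all prime.
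\end{assume}

We will also use Hilbert's irreducibility theorem in the following form (see~\cite[\S\S3.2--3.4]{Ser08}). Let $Z\to\A^1$ be a non-constant map from a geometrically integral curve over $\QQ$, and let $k$ be a number field. Then, for all $s_0$ outside a \textbf{thin} subset of $\QQ$, the fiber over $s_0$ has the generic degree and remains the spectrum of a field after base change to $k$. Finite unions of thin sets are thin, and a thin set contains $O(x^{1/2}\log x)$ integers in $[1,x]$. In particular, every reduced residue class contains infinitely many primes outside any given thin set.

\subsection{Suitable pencils}\label{ss:slice}

From now on we assume Condition (G). By (G)(3) the function $s$ is non-constant on $\Gamma$, so $d=\deg_tP$ is positive. We write $U(\ZZ_\ell)=U(\QQ_\ell)\cap\ZZ_\ell^4$, and $\ZZ_S$ for the ring of $S$-integers.

Fix a finite set of primes $S$ and non-empty open sets $W_\ell\subseteq U(\QQ_\ell)$ for all primes $\ell$, such that $W_\ell=U(\ZZ_\ell)$ for $\ell\notin S$. We must find a rational point lying in every $W_\ell$. Enlarging $S$, we may assume that:
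\begin{enumerate}[(S1)]
\item $S$ contains all primes $\ell\leq4d+3$;
\item $c,A,B,C,P,R_0$ and $\Delta/R_0$ have coefficients in $\ZZ_S$;
\item the coefficients of $P$, as a polynomial in $t$, generate the unit ideal of $\ZZ_S[s]$.
\end{enumerate}
The last condition can be met because these coefficients are coprime in $\QQ[s]$.

\begin{define}
A point $(s,t)\in\QQ_\ell^2$ is \textbf{good at $\ell$} if $s\Delta R$ does not vanish there and the fiber above it meets $W_\ell$.
\end{define}

The projection to the $(s,t)$-plane is smooth where $R\neq0$, so the good points form an open subset of $\QQ_\ell^2$. This subset is non-empty, since $W_\ell$ is an $\ell$-adic manifold of dimension $3$ and the locus $s\Delta R=0$ in $U$ has dimension at most $2$.

\begin{prop}\label{p:slice}
There exist a prime $\sigma\notin S$ and a positive $S$-unit $\kappa$ such that $s_0=\kappa\sigma$ has the following properties, where $S'=S\cup\{\sigma\}$.
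\begin{enumerate}[(1)]
\item For each $\ell\in S'$ there is a $t_\ell\in\QQ_\ell$ such that $(s_0,t_\ell)$ is good at $\ell$.
\item The polynomial $P(s_0,t)$ has degree $d$. If $\theta$ is one of its roots, the field $L=\QQ\big(\theta,\sqrt{\Delta(s_0,\theta)}\big)$ has degree $2d$ and has no quadratic subfield unramified outside $S'$.
\item In type I, $j(s_0)\neq0$. In type II, $m(s_0)$ is non-zero and has odd valuation at some prime $\ell_1\notin S'$.
\end{enumerate}
\end{prop}
\begin{proof}
For $\ell\in S$ choose a good point $(s_\ell,t_\ell)$, and let $\kappa=\prod_{\ell\in S}\ell^{\val_\ell(s_\ell)}$. Property (1) holds at the primes of $S$ as soon as $\sigma$ is close to the unit $s_\ell/\kappa$ for each $\ell\in S$. This is ensured by taking $\sigma$ in a suitable reduced residue class. It therefore suffices to show that the other properties hold when $\sigma$ is large and $s_0$ avoids a thin set.

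Let $k$ be the field generated by the square roots of all $S$-units. By (G)(2) and (G)(3), the field $\QQ(\Gamma)(\sqrt{s},\sqrt{\Delta})$ is the function field of a geometrically integral curve of degree $4d$ over the $s$-line. Hence, outside a thin set, $P(s_0,t)$ has degree $d$ and $[kL(\sqrt{s_0}):k]=4d$. It follows that $L$ has degree $2d$ and is linearly disjoint from $k(\sqrt{s_0})=k(\sqrt\sigma)$. The latter field contains every quadratic field unramified outside $S'$, so (2) holds.

In type I, property (3) excludes finitely many $s_0$. In type II it can fail only if $\eta s_0^im(s_0)$ is a square for some $i\in\{0,1\}$ and some $\eta$ in the finite group $\ZZ_S^*/(\ZZ_S^*)^2$. By (G)(4) the functions $s^im(s)$ are not squares in $\ovl{\QQ}(s)$, so these $s_0$ form a thin set.

It remains to prove (1) at $\sigma$. By (G)(1) and the Lang--Weil estimate, the surface $\varphi(0,t,u,v)=0$ has a smooth $\FF_\sigma$-point when $\sigma$ is large. Since $\sigma\mid s_0$, Hensel's lemma lifts it to a $2$-dimensional manifold of $\ZZ_\sigma$-points on $\varphi(s_0,t,u,v)=0$. The locus $\Delta R=0$ on this surface is a finite union of conics, so one of these points avoids it.
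\end{proof}

Fix $s_0,\theta$ and $L$ as in Proposition~\ref{p:slice}. Put $j_0=j(s_0)$ and $m_0=m(s_0)$. Both are $S'$-integers.

\begin{define}
A prime $\ell\notin S'$ is \textbf{harmless} if $j_0$ is non-zero modulo $\ell$ (in type I), or if $m_0$ is a non-zero square modulo $\ell$ (in type II).
\end{define}

\begin{rem}\label{r:harmless}
In type I all large primes are harmless. In type II, let $S_m$ be the set of primes outside $S'$ which divide $m_0$; in type I we put $S_m=\emptyset$. In type II, by quadratic reciprocity, whether a large prime is harmless depends only on its residues modulo $8$ and modulo the primes of $S'\cup S_m$. If all these residues but the one modulo $\ell_1$ are fixed, it is harmless for exactly one of the two values of its quadratic character modulo $\ell_1$.
\end{rem}

\begin{lem}\label{l:harmless}
Let $\ell$ be a harmless prime and let $t\in\ZZ_\ell$ be such that $\ell$ divides $\Delta(s_0,t)$. Then the fiber over $(s_0,t)$ has a $\ZZ_\ell$-point.
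\end{lem}
\begin{proof}
As $s_0$ is a unit at $\ell$, it is enough to solve \eqref{e:w} in $\ZZ_\ell$. We have $t\equiv c^2/s_0\pmod\ell$, so this equation reduces to $w^2=2j_0v+m_0$. In both types the reduction has a smooth $\FF_\ell$-point, and Hensel's lemma applies.
\end{proof}

\subsection{Fibers with a fixed quadratic field}\label{ss:field}

\begin{prop}\label{p:field}
There exist a harmless prime $\rho$, unramified in $L$, and a positive $S'$-unit $\kappa'$ such that, with $D=\kappa'\rho$, the point $\big(s_0,(c^2-D)/s_0\big)$ is good at every prime of $\Sigma=S'\cup\{\rho\}$.
\end{prop}
\begin{proof}
For $\ell\in S'$ put $\Delta_\ell=\Delta(s_0,t_\ell)\neq0$, and let $\kappa'=\prod_{\ell\in S'}\ell^{\val_\ell(\Delta_\ell)}$. By Dirichlet's theorem and Remark~\ref{r:harmless} there are infinitely many harmless primes $\rho$ as close as we wish to $\Delta_\ell/\kappa'$ for all $\ell\in S'$. Choose one which is unramified in $L$. Then $(c^2-D)/s_0$ is close to $t_\ell$, so our point is good at each $\ell\in S'$. In particular $s\Delta R$ does not vanish there. The value of $\Delta$ at this point is $D$, so the point is good at $\rho$ by Lemma~\ref{l:harmless}.
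\end{proof}

Let $K=\QQ(\sqrt D)$. This is a real quadratic field, ramified at $\rho$ and unramified outside $\Sigma$, so the notation of \S\ref{s:norm} applies. Define
$$ t(\tau)=\frac{c^2-D\tau^2}{s_0},\qquad f(\tau)=P(s_0,t(\tau)),\qquad a(\tau)=-s_0R(s_0,t(\tau)), $$
and let $U_\tau$ be the fiber over $(s_0,t(\tau))$. On it we have $\Delta=D\tau^2$. By \eqref{e:z}, for $\tau\neq0$ the map
\begin{equation}\label{e:xi}
(u,v)\longmapsto\xi=z+\tau w\sqrt D
\end{equation}
identifies $U_\tau$ with the conic $\Nm(\xi)=a(\tau)$.

\begin{lem}\label{l:f}
The field $L$ satisfies the hypotheses of Proposition~\ref{p:chebotarev}. The polynomial $f\in\ZZ_\Sigma[\tau]$ is even, is irreducible over $\QQ$ of degree $2d$, has a root in $KL$, and is non-zero modulo every prime $\ell\notin\Sigma$.
\end{lem}
\begin{proof}
The prime $\rho$ ramifies in $K$ but not in the Galois closure of $L$, which gives the first hypothesis. A quadratic subfield of $L$ unramified outside $\Sigma$ is also unramified at $\rho$, so the second follows from Proposition~\ref{p:slice}(2).

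The element $\tau_1=\sqrt{\Delta(s_0,\theta)}/\sqrt D$ of $KL$ satisfies $t(\tau_1)=\theta$. Hence it is a root of $f$ and generates $KL$ over $K$. Since $[KL:K]=2d=\deg f$, the polynomial $f$ is irreducible even over $K$. For $\ell\notin\Sigma$, the polynomial $P(s_0,t)$ is non-zero modulo $\ell$ by (S3), and $t(\tau)$ is non-constant modulo $\ell$. This gives the last claim.
\end{proof}

The next lemma expresses the conditions $W_\ell$ in terms of $\xi$. In part (1) it is essential that $\Lambda_\ell$ does not depend on $\tau$.

\begin{lem}\label{l:local}\
\begin{enumerate}[(1)]
\item For each $\ell\in\Sigma$ there are a neighborhood $\Omega_\ell\subseteq\ZZ_\ell^*$ of $-1$ and a compact open subgroup $\Lambda_\ell\subseteq T(\QQ_\ell)$ with the following property. For every $\tau\in\Omega_\ell$ there is an element $\xi_\ell\in K_\ell$ of norm $a(\tau)$ such that all elements of $\Lambda_\ell\xi_\ell$ correspond under \eqref{e:xi} to points of $W_\ell$.
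\item Let $\ell\notin\Sigma$ and $\tau\in\ZZ_\ell^*$. Then $\val_\ell a(\tau)=\val_\ell f(\tau)$, and every $\xi\in\OO_\ell$ of norm $a(\tau)$ corresponds to a point of $U(\ZZ_\ell)$.
\item Let $\tau=p$ be a prime outside $\Sigma$. If $\xi_p\in K_p$ corresponds to a point of $U(\ZZ_p)$, then so does $h\xi_p$ for every $h\in1+p\OO_p$ of norm $1$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By Proposition~\ref{p:field} we have $a(-1)\neq0$, and for $\tau=-1$ some $\xi^0\in K_\ell^*$ corresponds to a point of $W_\ell$. The inverse of \eqref{e:xi} is continuous in $(\tau,\xi)$. Hence there are a neighborhood $\Omega_\ell$ of $-1$ and a compact open subgroup $G\subseteq K_\ell^*$ such that every pair $(\tau,\xi)\in\Omega_\ell\times G\xi^0$ with $\Nm(\xi)=a(\tau)$ gives a point of $W_\ell$. Since $\Nm(G)$ is open in $\QQ_\ell^*$, we may shrink $\Omega_\ell$ so that $a(\Omega_\ell)\subseteq\Nm(G\xi^0)$. Now take $\Lambda_\ell=G\cap T(\QQ_\ell)$.

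(2) We have $t(\tau)\in\ZZ_\ell$ and $\OO_\ell=\ZZ_\ell[\sqrt D]$. The elements $s_0$, $\tau$ and $\Delta=D\tau^2$ are units, and by (S2) so is the value of $R_0$. Both claims follow.

(3) Write $h=x+y\sqrt D$ with $x\in1+p\ZZ_p$ and $y\in p\ZZ_p$. Then $x-1=Dy^2/(x+1)$ lies in $p^2\ZZ_p$. If $\xi_p$ has coordinates $v,w,z$, then $h\xi_p$ has coordinates
$$ w'=xw+\frac{y}{p}\,z,\qquad v'=xv+\frac{y}{p}\,w+\frac{x-1}{Dp^2}\,J. $$
Both lie in $\ZZ_p$, and hence so does $u'=(w'-cv'-A)/s_0$.
\end{proof}

\subsection{Admissible fibers}\label{ss:admissible}

The groups $\Lambda_\ell$ of Lemma~\ref{l:local}(1) define a level $\Lambda$, with class group $\Cl$. By Lemma~\ref{l:f} and Proposition~\ref{p:chebotarev} we may choose a switching set such that every switching prime $\ell$ is congruent to $3$ modulo $4$ and $f$ has a root modulo $\ell$. We take these primes outside $S_m$, and so large that the roots of $f$ modulo $\ell$ are simple and different from $0,\pm1$. This is possible because $f$ is irreducible of degree at least $2$. Let $b$ be as in Construction~\ref{c:b}.

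\begin{define}\label{d:admissible}
A prime $p\notin\Sigma$ is \textbf{admissible} if
\begin{enumerate}[(1)]
\item $p\in\Omega_\ell$ for every $\ell\in\Sigma$;
\item $p$ is harmless, $p$ splits in $K$, $\left(\frac bp\right)=-1$ and $(p-1)/2$ is prime;
\item $f(p)$ has valuation $1$ at every switching prime and at one further prime $q\notin\Sigma\cup\{p\}$, and has valuation $0$ at all other primes outside $\Sigma$.
\end{enumerate}
\end{define}

\begin{prop}\label{p:admissible}
Assume \textup{(H)}. Then there are infinitely many admissible primes.
\end{prop}
\begin{proof}
Let $\Sigma_1$ be the union of $\Sigma$, $S_m$ and the set of switching primes. These three sets are disjoint. We impose congruence conditions on $p$ at the primes of $\Sigma_1$, in the following order.

\begin{enumerate}[(a)]
\item For $\ell\in\Sigma$ we require $p$ to be so close to $-1$ that $p\in\Omega_\ell$ and $p\equiv-1$ modulo $\ell$ (modulo $8$ if $\ell=2$). Then $p\equiv-1$ modulo the discriminant of $K$. The quadratic character of a real field is even, so such a prime $p$ splits in $K$.

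\item For $\ell\in S_m$ we fix a residue modulo $\ell$ which is neither $0$, nor $1$, nor a root of $f$. At most $2d+1$ non-zero residues are excluded, and $(\ell-1)/2>2d+1$ by (S1). So we may also prescribe the quadratic character of this residue. By Remark~\ref{r:harmless} we can make these choices so that all large primes $p$ satisfying (a) and (b) are harmless.

\item For each switching prime $\ell$ we fix a residue modulo $\ell^2$ on which $f$ has valuation exactly $1$. It exists because $f$ has a simple root modulo $\ell$, and it is not congruent to $0$ or $\pm1$ modulo $\ell$. Since $f$ is even, the negative of this residue would serve equally well. By Construction~\ref{c:b} and quadratic reciprocity, the symbol $\left(\frac bp\right)$ is determined by (a) and the quadratic character of $p$ modulo $\ell_*$, and it changes sign with the latter. As $\ell_*\equiv3\pmod4$, one of the two signs at $\ell_*$ gives $\left(\frac bp\right)=-1$. We choose that sign.
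\end{enumerate}

Let $p_0$ be a positive integer satisfying these congruences, and let $Q$ be a product of high powers of the primes in $\Sigma_1$. Consider the polynomials
$$ f_1(x)=p_0+Qx,\qquad f_2(x)=\frac{f_1(x)-1}{2},\qquad
f_3(x)=\pm f(f_1(x))\prod_{\ell\in\Sigma_1}\ell^{-\val_\ell f(p_0)}, $$
with the sign chosen to make the leading coefficient of $f_3$ positive. They are irreducible over $\QQ$.If $Q$ is sufficiently divisible, all three have integer coefficients and reduce to non-zero constants modulo each $\ell\in\Sigma_1$. For $f_2$ this holds because $p_0\equiv-1\pmod8$ and $p_0\not\equiv1$ modulo the odd primes of $\Sigma_1$. Modulo a prime $\ell\notin\Sigma_1$, the product $f_1f_2f_3$ is a non-zero polynomial of degree at most $2d+2<\ell$, by Lemma~\ref{l:f} and (S1). Thus $f_1f_2f_3$ has no fixed prime divisor.

By (H) there are arbitrarily large $x$ for which $p=f_1(x)$, $(p-1)/2=f_2(x)$ and $q=f_3(x)$ are all prime. For large $x$ the prime $q$ exceeds $p$ and all primes of $\Sigma_1$, and $p$ is admissible.
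\end{proof}

\subsection{Proof of the main theorem}\label{ss:proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Proposition~\ref{p:admissible} we may choose an admissible prime $p$ large enough for Proposition~\ref{p:final-step} to apply. Let $q$ be as in Definition~\ref{d:admissible} and put $a=a(p)$. By Lemma~\ref{l:local}(2), the number $a$ has valuation $1$ at $q$ and at the switching primes, and is a unit at all other primes outside $\Sigma\cup\{p\}$.

We choose local elements $\xi_\ell\in K_\ell$ of norm $a$ as follows.
\begin{enumerate}[(1)]
\item For $\ell\in\Sigma$ we take the element given by Lemma~\ref{l:local}(1).
\item The prime $p$ is harmless and divides $\Delta=Dp^2$. By Lemma~\ref{l:harmless} the fiber $U_p$ has a $\ZZ_p$-point, and we let $\xi_p$ correspond to it.
\item A switching prime $\ell$ splits in $K$, and we take $\xi_\ell=(1,a)\in\OO_\ell$.
\item At any other prime $\ell\neq q$, the field $K$ is unramified and $a$ is a unit. Hence $a$ is the norm of some $\xi_\ell\in\OO_\ell^*$.
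\item We have now shown that the Hilbert symbol $(a,D)_\ell$ is trivial at every prime $\ell\neq q$. It is trivial at the real place since $D>0$. By the reciprocity law it is trivial at $q$. As $\val_q(a)=1$ and $D$ is a unit at $q$, the prime $q$ splits in $K$. We take $\xi_q=(1,a)\in\OO_q$.
\end{enumerate}

Proposition~\ref{p:final-step} now provides an element $\xi\in K$ of norm $a$, which corresponds under \eqref{e:xi} to a rational point of $U_p\subseteq U$. The three conclusions of that proposition, combined respectively with the three parts of Lemma~\ref{l:local}, show that this point lies in $W_\ell$ for $\ell\in\Sigma$, for $\ell\notin\Sigma\cup\{p\}$, and for $\ell=p$. It therefore lies in $W_\ell$ for every prime $\ell$, as required.
\end{proof}

\end{document}
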